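\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{defin}{Definition}[section]
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{theorem}[defin]{Theorem}
\newtheorem*{rema}{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\pa{\partial}
\def\ep{\varepsilon}
\def\bg{\mathbf{g}}
\def\bR{\mathbf{R}}
\def\C{\mathcal{C}}
\def\w{\mathsf{w}}
\def\jx{\langle x\rangle}
\def\tr{\operatorname{tr}}
\def\div{\operatorname{div}}
\def\Hess{\operatorname{Hess}}

\title[A gauge independent counterexample]{A gauge independent counterexample to well-posedness of Einstein's equations at the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the Einstein vacuum equations are ill-posed at the scale invariant regularity $H^{3/2}\times H^{1/2}$, regardless of the gauge. There are smooth, maximal, asymptotically flat data, arbitrarily close to the Euclidean data in this norm and in $L^\infty$, such that every foliation with lapse bounded above and below reaches, in an arbitrarily short time, a leaf on which the norm is large in all uniformly elliptic coordinates. The cause is a large blueshift of an exact gravitational wave.
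\end{abstract}

\section{Introduction}
Initial data for the Einstein vacuum equations $\operatorname{Ric}(\bg)=0$ consist of a Riemannian metric $g$ and a symmetric tensor $k$ on $\R^3$ that satisfy the constraint equations. For maximal data these are
\begin{equation}\label{eq:constraints}
S_g=|k|_g^2,\qquad \div_g k=0,\qquad \tr_g k=0,
\end{equation}
where $S_g$ is the scalar curvature. The scaling $(g,k)\mapsto(g(\lambda x),\lambda k(\lambda x))$ preserves the equations and the critical norm
\begin{equation}
\|(g,k)\|_*=\|\pa g\|_{\dot H^{1/2}}+\|k\|_{\dot H^{1/2}}.
\end{equation}
Here $\dot H^{1/2}\subset L^3$ is the completion of $C_0^\infty(\R^3)$. We ask whether a solution that is initially small in this norm stays bounded in it for a definite time, in some gauge.

Klainerman-Rodnianski \cite{KR} and Smith-Tataru \cite{ST} proved local existence in wave coordinates for data in $H^s\times H^{s-1}$, $s>2$. Ettinger-Lindblad \cite{EL} showed that this fails for $s=2$. That failure is due to the coordinates, since Klainerman-Rodnianski-Szeftel \cite{KRS} control the curvature in $L^2$ along a maximal foliation. Below scaling the obstruction is geometric: trapped surfaces can form from data that are small in $H^s$, $s<3/2$, see An-Luk \cite{AL} and the discussion in \cite{LM}. At the critical level, Luk-Moschidis \cite{LM} exclude trapped surfaces in data that are small in $B^{3/2}_{2,1}$, and Shen \cite{Sh} treats the stability of Minkowski space under borderline decay, which is a condition in weighted norms. Well-posedness in the critical Sobolev space has remained open, see Shen-Wan \cite{SW}. For other geometric wave equations it is part of a general conjecture \cite{KS}. Small critical norms do control the solution for wave maps \cite{T} and for Yang-Mills fields in $4+1$ dimensions \cite{KT}, once a suitable gauge is used.

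We show that for Einstein's equations no gauge achieves this. By a \emph{foliation of length $T$} of a development we mean a smooth function $\tau$ with timelike gradient, defined between the initial slice $\Sigma_0$ and a later slice $\Sigma_T$, whose level sets $\Sigma_\tau$, $0\le\tau\le T$, are Cauchy hypersurfaces. Its lapse is $N=|\bg(D\tau,D\tau)|^{-1/2}$, its future unit normal is $n$, and $(g_\tau,k_\tau)$ are the data on $\Sigma_\tau$. Spacetime tensors are measured with the Riemannian metric $\bg+2n\otimes n$, and $\delta$ is the Euclidean metric.

\begin{theorem}\label{th:main}
Let $\ep>0$ and $\Lambda\ge1$. There is a smooth asymptotically flat solution $(g,k)$ of \eqref{eq:constraints} on $\R^3$ with
\begin{equation}\label{eq:small}
\|g-\delta\|_{L^\infty}+\|\pa g\|_{H^{1/2}}+\|k\|_{H^{1/2}}\le\ep
\end{equation}
and the following property. Every foliation of length $\ep$ of its maximal globally hyperbolic development with $\Lambda^{-1}\le N\le\Lambda$ has a leaf $\Sigma_\tau$ such that
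\begin{equation}\label{eq:large}
\|(g_\tau,k_\tau)\|_*>\Lambda
\end{equation}
in every coordinate system $\Sigma_\tau\to\R^3$ in which $\Lambda^{-1}\delta\le g_\tau\le\Lambda\delta$. On the same leaf the curvature tensor satisfies
\begin{equation}\label{eq:curv}
\|\bR\|_{L^2(\Sigma_\tau)}\ge\Lambda\|\bR\|_{L^2(\Sigma_0)}.
\end{equation}
\end{theorem}

\begin{rema}
Nothing is assumed about the shift, and the coordinates may be chosen separately on each leaf. For small solutions in the maximal foliation of \cite{KRS} the condition on the lapse is automatic. Indeed $\Delta_gN=|k|^2N$ and $N\to1$ at infinity, so the maximum principle and Kato's inequality give $0\le1-N\le C\|k\|_{\dot H^{1/2}}^2$.
\end{rema}

Thus in any gauge the solution ceases to exist, or the metric or its inverse becomes large, or the critical norm inflates. By \eqref{eq:curv}, a small critical norm does not give an energy estimate at higher regularity either. To our knowledge this is the first ill-posedness result for the vacuum equations, at or above scaling, that does not depend on the gauge. We do not claim that these spacetimes are singular, and the theorem says nothing about $3/2<s<2$.

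The method comes from \cite{EL}, which builds on Lindblad \cite{L}. One writes down an exact gravitational wave, uses it only inside a domain of dependence, exploits a profile like $|\log|x||^\alpha$ with $\alpha<1/2$, and extends the data afterwards. In \cite{EL} the logarithm is in the wave, and its square spoils one component of the metric in wave coordinates. We put it in the rapidity of the initial slice. It is then exponentiated, and it changes the frequency of the wave, which no choice of coordinates can undo. In place of a plane wave we use a spherical wave of Robinson-Trautman \cite{RT}. In \cite{EL} the data are extended by a theorem of Czimek \cite{Cz}. We need an extension at critical regularity, and obtain it by gluing in a cone as in Carlotto-Schoen \cite{CS}, with explicit kernels of the kind used in \cite{MT,IMOT}.

\section{The heuristic argument and the exact wave}
\subsection{A logarithmic boost}
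This subsection is motivation only. Consider a slice of Minkowski space that is boosted with rapidity $\beta(|x|)$ at distance $|x|$ from a point. Then $|k|\sim|\beta'|$. If $\beta$ increases by $\eta$ on each of $J$ dyadic scales, the critical norm is about $\eta\sqrt J$, while the total rapidity is $\eta J$. So a slice with small norm can carry an arbitrarily large boost $K=e^{\eta J}$ between small and large scales.

Now put a pulse of unit size and amplitude $\eta$ at the center. When it has reached radius $v$ it has amplitude $\eta/v$ and area $v^2$. If an observer sees it with frequency $\omega$, the square of its critical norm is about
$$
(\eta/v)^2\cdot\omega^3\cdot v^2\omega^{-1}=\eta^2\omega^2 .
$$
Initially $\omega\sim1$. Observers at rest with respect to the large scales see $\omega\sim K$ in the direction of the boost, and bounds on the lapse force a foliation to see this frequency on average. The norm therefore grows to $\eta K$.

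An entire maximal slice of Minkowski space is a hyperplane. However, the pulse in the forward direction depends only on the data outside a backward cone, and there the slice can be both maximal and boosted. Inside the cone we modify the data to satisfy the constraints.

\subsection{The exact wave}
Let $m$ be the Minkowski metric and $x'=(x_2,x_3)$. In the region $t+x_1>0$ set
$$
v=t+x_1,\qquad y=(y_2,y_3)=\frac{x'}{v},\qquad u=\frac{t^2-|x|^2}{v}.
$$
Then $t-x_1=u+v|y|^2$ and $m=-du\,dv+v^2|dy|^2$. Indices $A,B$ take the values $2,3$. For a function $\phi(u,y)$ we write $\phi_A=\pa\phi/\pa y_A$ and define
\begin{equation}\label{eq:metric}
\begin{gathered}
\bg=-du\,\theta^1+(\theta^2)^2+(\theta^3)^2,\\
\theta^1=e^{-\phi}(dv-v\phi_A\,dy_A),\qquad\theta^A=v\,dy_A.
\end{gathered}
\end{equation}
In terms of $r=ve^{-\phi}$ this is
\begin{equation}\label{eq:RT}
\bg=-du\,dr-r\phi_u\,du^2+r^2e^{2\phi}|dy|^2,
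\end{equation}
which is the Robinson-Trautman form with zero mass parameter. We use the following classical result, see \cite{RT} and \cite[\S28.1]{Ex}.

\begin{lemma}\label{lm:RT}
Where $\phi$ is harmonic in $y$, the metric \eqref{eq:RT} is Ricci flat and
$$
\bR=\sum_{A,B}\alpha_{AB}\,(du\wedge\theta^A)\otimes(du\wedge\theta^B).
$$
Here $r\alpha_{AB}$ is a nonzero numerical constant times the Hessian of $\phi_u$ for the metric $e^{2\phi}|dy|^2$, in the frame $e^{-\phi}\pa_{y_A}$.
\end{lemma}

Fix $\kappa=10^{-4}$, a nonzero $\psi\in C_0^\infty((0,\kappa))$, and a cutoff $\chi(y)$ equal to $1$ for $|y|\le10$ and to $0$ for $|y|\ge20$. For small $\eta>0$ we take
$$
\phi=\eta\,\psi(u)\chi(y)(y_2^2-y_3^2).
$$
By Lemma \ref{lm:RT}, for $|y|\le1$ and with a constant $c_0\ne0$,
\begin{equation}\label{eq:alpha}
\alpha_{22}=c_0\,\eta\,\psi'(u)\,v^{-1}(1+O(\eta)).
\end{equation}
We extend $\bg$ by $m$ to $v\le0$. It is then smooth outside the null segment $\{v=0,\ x'=0,\ 0\le t\le\kappa/2\}$, and it differs from $m$ only where $t>|x|$. Let $\mathcal O$ be the complement in $\R^{1+3}$ of the closure of $\{v>0,\ 0\le u\le\kappa,\ |y|\ge10\}$. Then $\bg$ is smooth and Ricci flat in $\mathcal O$. Points outside $\mathcal O$ with $t\ge1/2$ have their spatial part in the interior of the cone
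$$
\C=\{x\in\R^3;\ x_1\le-|x'|\},
$$
because $2x_1\le-v(|y|^2-1)$ and $|x'|=v|y|$.

\section{The data outside and inside the cone}
From now on
\begin{equation}\label{eq:param}
K=\exp(\log^2\eta),\qquad\rho=K^{1/\eta},
\end{equation}
and constants do not depend on $\eta$. Let $b$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$.

\begin{defin}
Let $B_\beta$ be the boost that multiplies $t+x_1$ by $e^{-\beta}$ and $t-x_1$ by $e^{\beta}$. On $\mathcal V=\{(s,x);\ |s|\le\jx/100\}$ we set
$$
\Psi(s,x)=(1,0)+B_{\beta(x)}(s,x),\qquad
\beta(x)=b\Big(\frac{\log|x|}{\log\rho}\Big)\log K .
$$
\end{defin}

Thus $\beta=0$ for $|x|\le\sqrt\rho$, $\beta=\log K$ for $|x|\ge\rho$, and $|\pa^j\beta|\le C_j\eta\jx^{-j}$ for $j\ge1$. Let $\w(x)=\min(1,(\rho/|x|)^{3/4})$ and let $X^j_a$ be the space with norm
$$
\|F\|_{X^j_a}=\sup_x\ \jx^{-a}\w(x)^{-1}\|F(x+\jx\,\cdot)\|_{C^{j,1/2}(|\cdot|\le1/2)}.
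$$
Multiplication is bounded from $X^j_a\times X^j_{a'}$ to $X^j_{a+a'}$, uniformly in $\rho$. The goal of this section is the following statement.

\begin{theorem}\label{th:data}
For small $\eta$ there are a smooth function $f$ and a smooth solution $(g,k)$ of \eqref{eq:constraints} on $\R^3$ such that:
\begin{itemize}
\item $\|f\|_{X^8_1}+\|g-\delta\|_{X^6_0}+\|k\|_{X^5_{-1}}\le C\eta$.
\item For $x\notin\C$, $(g,k)$ are the data induced by $\bg$ on $\Sigma=\{\Psi(f(x),x)\}$.
\item $\|(g,k)\|_*^2\le C\eta^2\log\rho$ and $\|\pa g\|_{L^2}^2+\|k\|_{L^2}^2\le C\eta^2\rho$.
\end{itemize}
\end{theorem}

In particular the data are asymptotically flat with decay rate $3/4$. We reduce the proof to three lemmas. Let $\C'=\C+(1/4,0,0)$.

\begin{lemma}\label{lm:G}
The metric $G=\Psi^*\bg$ satisfies $|\pa^j(G-m)|\le C_j\eta\jx^{-j}$ in $\mathcal V$ and equals $m$ for $|x|\ge\rho$. It is Ricci flat for $x\notin\C$. For $|x|\ge2$ the point $\Psi(s,x)$ is spacelike separated from the origin.
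\end{lemma}

\begin{lemma}\label{lm:lap}
There is a uniformly bounded linear map $\mathcal G:X^6_{-1}\to X^8_1$ such that $\Delta\mathcal GF-F$ is supported in $\C$ and belongs to $X^j_{-1}$ for every $j$.
\end{lemma}

\begin{lemma}\label{lm:cone}
For symmetric $h$ and symmetric trace free $\pi$ let
$$
\mathcal L(h,\pi)=(\pa_i\pa_jh_{ij}-\Delta h_{ii},\ \pa_i\pi_{ij}).
$$
Then $\mathcal L$ has a right inverse $\mathcal S$, given by convolution with kernels supported in $\C$. On functions supported in $\C'$ it is uniformly bounded from $X^4_{-2}$ to $X^6_0\times X^5_{-1}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lm:G}]
For $|x|\le\sqrt\rho$ the map $\Psi$ is a translation, and $|1+s|<|x|$ when $|x|\ge2$. For $|x|\ge\sqrt\rho$ we have $m(\Psi,\Psi)\ge|x|^2/2-CK|x|>0$, since $\sqrt\rho\gg K$. This proves the last claim, and shows that $G=\Psi^*m$ for $|x|\ge2$. If $\mathcal B$ generates the boosts, then
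$$
d\Psi=B_\beta\big(I+\mathcal B(s,x)\otimes d\beta\big).
$$
Since $B_\beta$ is an isometry, $\Psi^*m-m$ obeys the stated bounds and vanishes for $|x|\ge\rho$. For $|x|\le2$ we are in a fixed compact subset of $\{t\ge1/2\}$. There $\bg-m=O(\eta)$ in every $C^j$, and $\bg$ is Ricci flat for $x\notin\C$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:lap}]
The functions $1/|z|$ and $z_a/|z|^3$, $a=1,2,3$, are linearly independent on any ball. Hence there are Newtonian potentials $U_0,\dots,U_3$ of smooth functions with compact support in the interior of $\C$ such that $U_0=1+O(|x|^2)$ and $U_a=x_a+O(|x|^2)$ near $0$.

Use a dyadic partition of unity to write $F=\sum_{i\ge0}F_i$, with $F_0$ supported in $|x|\le2$ and $F_i$ in $|x|\sim2^i$. Let $f_i=\Delta^{-1}F_i$, $\tilde f_0=f_0$, and for $i\ge1$
$$
\tilde f_i=f_i-f_i(0)U_0(2^{-i}x)-2^i\sum_a\pa_af_i(0)U_a(2^{-i}x).
$$
This function is harmonic for $|x|\le c2^i$ and vanishes to second order at $0$. Normalize $\|F\|_{X^6_{-1}}=1$, and let $\w_i$ be the value of $\w$ at $|x|=2^i$. Where $\jx\sim2^l$ we get
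$$
|\tilde f_i|\le C\,2^i\w_i\min(2^{2(l-i)},2^{i-l}),
$$
and Schauder estimates give the same bound for the rescaled $C^{8,1/2}$ norm. Since $\w_i$ is nonincreasing and $2^{3i/4}\w_i$ is nondecreasing, the sum over $i$ is at most $C2^l\w_l$. We set $\mathcal GF=\sum\tilde f_i$. Then $\Delta\mathcal GF-F$ is a sum of dilates of the $\Delta U_a$, with coefficients $O(2^{-i}\w_i)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:cone}]
Let $\nu=x/|x|$, and let $\vartheta(\nu)$ be smooth, with integral one over the sphere and supported in the directions of $\C$. Taylor's formula along rays gives, for $Z\in C_0^\infty$,
\begin{equation}\label{eq:taylor}
Z(0)=\int\vartheta\,\frac{\nu_i\nu_j}{|x|}\,\pa_i\pa_jZ\,dx
=-\frac12\int\vartheta\,\nu_a\nu_b\nu_c\,\pa_a\pa_b\pa_cZ\,dx .
\end{equation}
So $P_{ij}=\vartheta\nu_i\nu_j/|x|$ satisfies $\pa_i\pa_jP_{ij}=\delta_0$, and $P-\frac12(\tr P)\delta$ is a fundamental solution for the first component of $\mathcal L$.

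For a vector field $Z$, write its symmetrized gradient as $e=\mathcal DZ+\lambda\delta$ with $\mathcal DZ$ trace free. The linearized Ricci tensor of $e$ vanishes, and that of $\lambda\delta$ is $-\frac12(\pa^2\lambda+(\Delta\lambda)\delta)$. Hence $\pa^2\lambda$ is a linear combination of the components of $\pa^2\mathcal DZ$. So is $\pa^3Z$, because $\pa_a\pa_bZ_l=\pa_ae_{bl}+\pa_be_{al}-\pa_le_{ab}$. Insert this in the last integral in \eqref{eq:taylor} and integrate by parts twice. The result is $Z_l(0)=-\int T^l_{ij}\pa_iZ_j\,dx$, where $T^l$ is symmetric, trace free, homogeneous of degree $-2$, smooth away from $0$ and supported in $\C$. This is a fundamental solution for the second component.

It remains to estimate the convolutions at a point $x$. Sources at points $z$ with $|z-x|\le3\jx/4$ are handled by Schauder estimates, since $\pa^2P$ and $\pa T^l$ are Calder\'on-Zygmund kernels. On the rest of the support the kernels are smooth at scale $\jx$. If $z\in\C'$ and $x-z\in\C$, then $|z|\le C\jx$. The bound therefore follows from
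$$
\int_{|z|\le C\jx}\langle z\rangle^{-2}\w(z)\,dz\le C'\jx\w(x).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:data}]
We first make the slice maximal outside $\C$. Up to sign, the mean curvature for $G$ of the graph $s=f(x)$ is $\Delta f+\mathcal N(f)$, where
$$
\mathcal N(f)=a^{ij}(G,\pa f)\,\pa_i\pa_jf+a'(G,\pa f)\cdot\pa G .
$$
Here $a^{ij},a'$ are smooth, $a^{ij}(m,0)=0$, and $G$ is evaluated on the graph. By Lemma \ref{lm:G}, $\|\mathcal N(0)\|_{X^6_{-1}}\le C\eta$. On a ball of small radius $\eta_0$ in $X^8_1$, the map $\mathcal N$ has Lipschitz constant at most $C(\eta+\eta_0)$. So $f=-\mathcal G\mathcal N(f)$ has a solution with $\|f\|_{X^8_1}\le C\eta$. By Lemma \ref{lm:lap}, its mean curvature is supported in $\C$ and lies in every $X^j_{-1}$. Interior elliptic regularity on balls of radius $\sim\jx$ gives $f\in X^j_1$ for all $j$.

The induced data $(g_0,k_0)$ satisfy $\|g_0-\delta\|_{X^6_0}+\|k_0\|_{X^5_{-1}}\le C\eta$, and the corresponding norms of every order are finite. By the Gauss-Codazzi equations, $(g_0,k_0)$ solve \eqref{eq:constraints} outside $\C$.

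Next we correct the data inside the cone. For $(h,\pi)$ as in Lemma \ref{lm:cone}, supported in $\C'$, put
$$
g=g_0+h,\qquad k=k_0+\pi-\tfrac13\tr_g(k_0+\pi)\,g,
$$
and write $(S_g-|k|_g^2,\ \div_gk)=\mathcal L(h,\pi)+\mathcal M(h,\pi)$. The remainder $\mathcal M$ consists of terms linear in $(g_0-\delta,k_0)$ and terms at least quadratic in $(g_0-\delta,k_0,h,\pi)$. Thus $\|\mathcal M(0)\|_{X^4_{-2}}\le C\eta$, and $\mathcal M$ has Lipschitz constant at most $C(\eta+\eta_0)$ on the ball of radius $\eta_0$ in $X^6_0\times X^5_{-1}$. Both $\mathcal M$ and $\mathcal S$ preserve support in $\C'$ and support in $\C$. Hence
$$
(h,\pi)=-\mathcal S\mathcal M(h,\pi)
$$
has a unique solution in this ball. It has norm $O(\eta)$, is supported in $\C$, and yields a solution of \eqref{eq:constraints}.

To see that it is smooth, replace $(g_0,k_0)$ by its translate by a small vector $z$. The contraction depends smoothly on $z$, and so does its fixed point. By uniqueness this fixed point is the translate of $(h,\pi)$, which is still supported in $\C'$. So $(h,\pi)$ is smooth.

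Finally, let $F$ be a component of $\pa g$ or $k$, decomposed dyadically as above. Then $\|F_i\|_{L^2}\le C\eta2^{i/2}\w_i$ and $\|\pa F_i\|_{L^2}\le C\eta2^{-i/2}\w_i$, so
$$
|\langle F_i,F_l\rangle_{\dot H^{1/2}}|\le C\eta^22^{-|i-l|/2}\w_i\w_l .
$$
The last two bounds follow from $\sum\w_i^2\le C\log\rho$ and $\sum2^i\w_i^2\le C\rho$.
\end{proof}

\section{Taking into account the bending of the slice}
We must check that the forward part of the wave is not influenced by the correction in $\C$. The slice $\Sigma$ is complete and spacelike for $m$, with bounded normal. It is therefore a uniformly spacelike entire graph over $\{t=0\}$, and a Cauchy hypersurface of Minkowski space. It is also spacelike for $\bg$, so future directed causal curves of $\bg$ can only cross it upwards, and it is acausal.

Let $\Sigma^\circ\subset\Sigma$ be the part with parameter $x\notin\C$, and let $\mathcal D$ be its domain of dependence in $(\mathcal O,\bg)$. Then $\mathcal D$ is open and globally hyperbolic \cite[Lemma 14.43]{O}. We use the theorem of Choquet-Bruhat and Geroch \cite{CG} in its standard local form: a globally hyperbolic vacuum development of an open subset of a data set embeds isometrically in the maximal development of the whole data set. So we may regard $\mathcal D$ as a subset of the maximal development of $(g,k)$.

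Let $Q=\{0\le u\le\kappa,\ |y|\le\kappa\}$, and let $W$ be the set of points with $v>0$ and $(u,y)\in Q$ that lie on or above $\Sigma$. It is ruled by the future complete null geodesics on which $(u,y)$ is constant. We call these the generators.

\begin{lemma}\label{lm:domain}
We have $W\subset\mathcal D$, and $v\ge1$ on $W$. If $v\ge C\rho$ at $P\in W$, with $C$ large, then $P$ is joined to $\Sigma^\circ$ by a causal curve in $\mathcal D$ of length at least $Kv/8$.
\end{lemma}

\begin{proof}
Let $Z$ be defined like $W$, but with $|y|\le1/10$. By Lemma \ref{lm:G}, $\Sigma$ meets $\{t\ge|x|\}$ only where $|x|\le2$, and there $t=1+O(\eta)$. Hence $t\ge3/4$ in $Z$. Since $2t=u+v(1+|y|^2)$, we get $v\ge1$ and $x_1=v-t>0$ in $Z$. In particular $Z\cap\Sigma\subset\Sigma^\circ$.

Along a future directed causal curve in $Z$ we have $du\ge0$, $\theta^1\ge0$ and $v^2|dy|^2\le du\,\theta^1$. Since $dv=e^\phi\theta^1+v\phi_Ady_A$, it follows that $d(u+v)\ge\frac12(du+\theta^1)$. Consequently $\int v^{-2}\theta^1\le8$, and by Cauchy-Schwarz
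$$
\int|dy|\le\sqrt{8\kappa}<0.03 .
$$
A past inextendible causal curve from $W$ therefore cannot reach $|y|=1/10$ within $Z$, and it has finite coordinate length in $Z$. So it either reaches $\Sigma^\circ$, or it reaches $u=0$ at a point $t(1,\nu)$ where the unit vector $\nu$ makes an angle less than $\pi/8$ with the $x_1$ axis.

In the second case the curve is in the half space $\Pi=\{t\le\nu\cdot x\}\subset\mathcal O$, near which $\bg=m$. It stays in $\Pi$ and meets $\Sigma$. At the point $\Psi(f(x),x)$ we have
$$
t-\nu\cdot x=1+\lambda\,(f(x)-\nu'\cdot x),
$$
where on the left $x$ is the spatial part of that point. Here $\lambda>0$, and the unit vector $\nu'$ is at least as close to the $x_1$ axis as $\nu$, because $\beta\ge0$. If the parameter $x$ is in $\C$, then $-\nu'\cdot x\ge|x|/3$. The right side is then positive, since $|f|\le C\eta\jx$ and $\lambda=1$ for $|x|\le1$. Hence $\Pi\cap\Sigma\subset\Sigma^\circ$, and $W\subset\mathcal D$.

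For the last claim, use the coordinates $(\bar t,\bar x)=B_{\log K}^{-1}(t,x)$. On $\Sigma$ they are $O(K\rho)$ when the parameter satisfies $|x|\le\rho$, and they equal $(f(x),x)+O(K)$ otherwise. So $\bar t\le|\bar x|/2+CK\rho$ on $\Sigma$. From $P$ follow the null curve with fixed $(v,y)$ back to $u=0$. At that point $\bar t=|\bar x|\ge Kv/2$. Then follow $-\pa_{\bar t}$ through the flat region down to $\Sigma$. This segment has length at least $Kv/4-CK\rho$.
\end{proof}

\section{Taking into account the choice of foliation}
Let $\tau$ be a foliation of length $T=K\rho$ with $\Lambda^{-1}\le N\le\Lambda$. In this section constants may depend on $\Lambda$, but not on the foliation. Each leaf meets each generator exactly once, so $\Sigma_\tau\cap W$ is a smooth graph $v=V(\tau,u,y)$ over $Q$. Define
$$
\omega=du(n),\qquad \sigma^2=1+\theta^2(n)^2+\theta^3(n)^2,\qquad
p=\frac K\omega,\qquad q=\frac{\sigma^2}{\omega^2v}.
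$$
Here $\omega>0$ is the observed frequency and $q$ measures the tilt of the leaf. The identity $\bg(n,n)=-1$ says that $\omega\,\theta^1(n)=\sigma^2$. On a leaf we have $|\nabla u|=\omega$, so its volume element is
\begin{equation}\label{eq:vol}
d\mu=\omega^{-1}v^2\,du\,dy .
\end{equation}
The proof of Theorem \ref{th:main} rests on two lemmas.

\begin{lemma}\label{lm:leaf}
There is a leaf on which $\int_Qp\,du\,dy\le C$ and $\int_Qq\,du\,dy\le C\log\rho$.
\end{lemma}

\begin{lemma}\label{lm:frame}
On any leaf, $\xi=\theta^2-\omega^{-1}\theta^2(n)\,du$ is a tangential unit covector, and in $W$
$$
|\nabla u|+|\nabla y|+|\nabla\xi|+|\nabla\log v|+|\nabla\log\omega|+|\nabla\log(1+q)|\le C(\Xi+|k_\tau|),
$$
where $\Xi=\omega(1+q)$ and $\nabla$ is the connection of the leaf.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lm:leaf}]
Causal curves between $\Sigma_0$ and $\Sigma_T$ have length at most $\Lambda T$. By Lemma \ref{lm:domain} this gives $1\le V\le C\rho$. The generators are tangent to $-Du=2e^\phi\pa_v$, so $\omega=2Ne^\phi\pa_v\tau$, that is $\pa_\tau V=2Ne^\phi/\omega$. Hence
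$$
\frac1T\int_0^Tp\,d\tau\le\frac{CK\rho}{T}=C
$$
on each generator. Integrating over $Q$ gives a leaf with the first bound. The vector $\pa_u+V_u\pa_v$ is orthogonal to $n$, which means that $\theta^1(n)=-\omega e^{-\phi}V_u$. Thus $q=-e^{-\phi}\pa_u\log V$, and the second bound holds on every leaf.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:frame}]
From \eqref{eq:RT} we compute
\begin{align*}
\Hess u&=\phi_u\,du^2-2r^{-1}\big((\theta^2)^2+(\theta^3)^2\big),\\
D_X\theta^A&=-\theta^A(X)\,d\log v+v^{-1}\phi_A\theta^B(X)\theta^B-\tfrac12e^{-\phi}\phi_{uA}X(u)\,du,
\end{align*}
and $d\log v=r^{-1}\theta^1+v^{-1}\phi_B\theta^B$. For $\Omega=du\wedge\theta^2$ it follows that
\begin{multline*}
D_X\Omega=\phi_uX(u)\,\Omega-\frac2r\,\theta^3(X)\,\theta^3\wedge\theta^2-\frac1r\,\theta^2(X)\,du\wedge\theta^1\\
+\frac1v\big(\phi_2\theta^3(X)-\phi_3\theta^2(X)\big)\,du\wedge\theta^3 .
\end{multline*}

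In the norm defined by $n$ we have $|du|\le C\omega$, $|\theta^1|\le C\sigma^2/\omega$ and $|\theta^A|\le C\sigma$. The covectors $\theta^A-\omega^{-1}\theta^A(n)du$ are orthonormal and annihilate $n$. Hence $|du\wedge\theta^A|\le C\omega$ and $|\theta^2\wedge\theta^3|\le C\sigma$. By Hodge duality also $|du\wedge\theta^1|\le C\sigma$. Since $r\sim v\ge1$ and $\sigma/v=\omega\sqrt{q/v}\le\Xi$, we obtain
\begin{gather*}
|dy|+|d\log v|\le C\Xi,\qquad |D\theta^A|\le C(\sigma\Xi+\omega^2),\\
|D\Omega|\le C\big(\omega^2+\sigma^2/v+\sigma\omega/v\big)\le C\omega\Xi .
\end{gather*}

Now $\Omega(n,\cdot)=\omega\xi$, so $|\nabla(\omega\xi)|\le C\omega(\Xi+|k_\tau|)$. As $\xi$ has unit length, this bounds both $\nabla\log\omega$ and $\nabla\xi$. Finally $|\nabla\sigma|\le C(\sigma\Xi+\omega^2+\sigma|k_\tau|)$ and $q\omega^2/\sigma=\sigma/v$, so that $|\nabla q|\le C(1+q)(\Xi+|k_\tau|)$.
\end{proof}

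\begin{proof}[Proof of Theorem \ref{th:main}]
We work on the leaf given by Lemma \ref{lm:leaf}. Let $E=\bR(n,\cdot,n,\cdot)$. By Lemma \ref{lm:RT}, $E(\xi,\xi)=\omega^2\alpha_{22}$. Fix a nonzero smooth $\zeta(y)\ge0$ supported in $|y|<\kappa$, and set
$$
\Theta=\psi'(u)\zeta(y)\,\Theta_0,\qquad \Theta_0=\frac1{v\,\omega\,(1+q)(1+p)^2}.
$$
Extended by zero outside $W$, $\Theta$ is smooth and compactly supported on the leaf. Let $I=\int E(\xi,\xi)\,\Theta\,d\mu$. By \eqref{eq:alpha}, \eqref{eq:vol}, Jensen's inequality and Lemma \ref{lm:leaf},
\begin{equation}\label{eq:lower}
|I|\ge c\,\eta\int_Q\frac{\psi'(u)^2\zeta(y)}{(1+p+q)^3}\,du\,dy\ge c\,\eta\,(\log\rho)^{-3}.
\end{equation}

Suppose that \eqref{eq:large} fails in some coordinates with $\Lambda^{-1}\delta\le g_\tau\le\Lambda\delta$. Then $\Gamma=|\pa g_\tau|+|k_\tau|$ satisfies $\|\Gamma\|_{L^3}\le C$. By the Gauss equation, $E$ equals the Ricci tensor of $g_\tau$ up to sign and up to terms quadratic in $k_\tau$. In these coordinates we therefore have
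$$
|I|\le\Big|\int\pa^2g_\tau\cdot\Phi\,dx\Big|+C\int\Gamma^2|\Theta|\,dx,
$$
where each component of $\Phi$ is a sum of terms $\Theta\,\xi_i\xi_j$ times smooth functions of $g_\tau$. By Lemma \ref{lm:frame}, $|\Phi|\le C\Theta_0$ and $|\pa\Phi|\le C\Theta_0(\Xi+\Gamma)$. Using \eqref{eq:vol}, $v\ge1$ and $\omega(1+p)=\omega+K$, we find on $\Sigma_\tau\cap W$
\begin{align*}
\int\Theta_0^j\,d\mu&\le\int_Q\frac{\omega^{j-1}}{(\omega+K)^{2j}}\,du\,dy\le CK^{-j-1},\qquad j=2,3,6,\\
\int\Theta_0^2\,\Xi^2\,d\mu&=\int_Q\frac{\omega^3}{(\omega+K)^4}\,du\,dy\le CK^{-1}.
\end{align*}
Hence $\|\Phi\|_{L^2}\le CK^{-3/2}$ and
$$
\|\pa\Phi\|_{L^2}\le CK^{-1/2}+C\|\Gamma\|_{L^3}\|\Theta_0\|_{L^6}\le CK^{-1/2}.
$$
By interpolation $\|\Phi\|_{\dot H^{1/2}}\le CK^{-1}$, and so
\begin{equation}\label{eq:upper}
|I|\le C\|\pa g_\tau\|_{\dot H^{1/2}}\|\Phi\|_{\dot H^{1/2}}+C\|\Gamma\|_{L^3}^2\|\Theta\|_{L^3}\le CK^{-1}.
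\end{equation}
By \eqref{eq:param}, $\log\rho=\eta^{-1}\log^2\eta$, while $K$ grows faster than every power of $1/\eta$. So \eqref{eq:lower} and \eqref{eq:upper} are incompatible for small $\eta$. This proves \eqref{eq:large}.

On the same leaf, Jensen's inequality gives
$$
\int|E|^2\,d\mu\ge c\,\eta^2K^3\int_Q\psi'(u)^2\zeta(y)\,p^{-3}\,du\,dy\ge c\,\eta^2K^3 .
$$
On $\Sigma_0$, Theorem \ref{th:data} and the Gauss-Codazzi equations give $|\bR|\le C\eta\jx^{-2}$, so $\|\bR\|_{L^2(\Sigma_0)}\le C\eta$. This proves \eqref{eq:curv} for small $\eta$.

It remains to rescale by $\lambda=T/\ep$. This turns foliations of length $T$ into foliations of length $\ep$. It leaves unchanged the lapse, the ellipticity constants, the critical norm and the ratio in \eqref{eq:curv}, and it multiplies the $L^2$ norms of $\pa g$ and $k$ by $\lambda^{-1/2}$. By Theorem \ref{th:data}, the square of the left side of \eqref{eq:small} is then at most
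$$
C\eta^2(1+\log\rho+\ep/K)\le C\eta\log^2\eta ,
$$
which is less than $\ep^2$ for small $\eta$.
\end{proof}

\end{document}
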